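\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\smin}{\operatorname{smin}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Failure of Time Symmetry for the Bartnik Mass]{Failure of Time Symmetry\\ for the Bartnik Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Bartnik mass of a time-symmetric region cannot in general be computed from time-symmetric extensions. There is a flat, strictly mean convex $3$-ball whose spacetime Bartnik mass is zero and whose Riemannian Bartnik mass is positive and finite. This holds whether extensions are required to have no apparent horizons, to have no minimal surfaces, or to keep the region outer-minimizing. The ratio of the two masses is also arbitrarily small on open sets of metrics with positive scalar curvature. For the outer-minimizing definition, the two masses already differ on a smooth domain in $\R^3$.

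The extensions of small mass come from a pp-wave that displaces one arm of a thin tube relative to the other, while leaving the tube flat and totally geodesic. A boost makes the energy of the wave arbitrarily small. Harmonic functions show that the same displacement has a definite cost in any time-symmetric extension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bartnik's quasi-local mass \cite{Bartnik89} assigns to a compact region of an initial data set the infimum of the ADM masses of its admissible asymptotically flat extensions. An admissible extension satisfies the dominant energy condition, together with a second condition that prevents it from hiding the region behind a small neck.

If the region $(\Omega,\gamma)$ is time-symmetric, there are two ways to take this infimum. Allowing all initial data sets $(M,g,k)$ gives the spacetime Bartnik mass $m_B$. Allowing only those with $k=0$ gives the Riemannian Bartnik mass $m_R$, which is the subject of most of the literature. Clearly $m_B\leq m_R$, and there is a simple heuristic for equality. Bartnik conjectured that $m_B$ is attained by a stationary extension and $m_R$ by a static one \cite{Bartnik89,Bartnik02}. The first minimization problem is invariant under time reversal, so a unique minimizing spacetime should be invariant as well, and hence static. The consistency of the two definitions amounts to the following.

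\begin{question}\label{q}
Is $m_B(\Omega,\gamma)=m_R(\Omega,\gamma)$ for every compact Riemannian $3$-manifold that has an admissible time-symmetric extension?
\end{question}

To our knowledge this has not been decided. On the Riemannian side, minimizers are static by work of Corvino \cite{Corvino} and Anderson--Jauregui \cite{AJ}. Huisken--Ilmanen \cite{HI} showed that a region with $m_R=0$ is locally flat, and Dong--Song \cite[Theorem~5.1]{DS} showed that its interior embeds in $\R^3$. Anderson--Jauregui \cite{AJ} used flat balls whose boundaries touch themselves to show that the infimum need not be attained, and our regions are of a similar shape. On the spacetime side, Szabados \cite{Szabados} argued that pure radiation should have zero quasi-local mass. Huang--Lee \cite{HL} found regions of pp-waves with $m_B=0$ in dimensions greater than eight, where such waves can be asymptotically flat. Other work on $m_B$ includes \cite{An,AKMS,MW}; see \cite{McCormick} for a survey.

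We answer Question~\ref{q} in the negative. The following is the first part of Theorem~\ref{thm:main}.

\begin{theorem}[Main theorem]\label{thm:intro}
There is a flat metric $\gamma$ on the closed $3$-ball $\Omega$, with strictly mean convex boundary, such that
\[
0=m_B(\Omega,\gamma)<m_R(\Omega,\gamma)<\infty .
\]
This holds for each of the three admissibility conditions in Definition~\ref{def:mass}.
\end{theorem}

Theorem~\ref{thm:main} also gives open sets of counterexamples with positive scalar curvature, and a counterexample that is a domain in $\R^3$.

The region is a thin tube in $\R^3$ that runs into itself. We place it in initial data of the form
\[
g=N^2dz^2+|d\xi-\nabla'V\,dz|^2,\qquad k=N\nabla^2z,\qquad (\xi,z)\in\R^2\times\R .
\]
For such data the dominant energy condition says that a single function is superharmonic on each plane $z=\mathrm{const}$. The function $V$ separates the two arms of the tube. Making $N$ large far from the tube then reduces the total energy as much as we wish, and a conformal change attaches a Schwarzschild end. In the other direction, we show that time-symmetric extensions of small mass cannot separate the arms. That part follows the method of Dong--Song, but we need a version that allows the metric on $\Omega$ to vary and also controls its boundary area.

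\begin{remark}
Our extensions of small mass have $k=0$ near infinity. The results are therefore the same if ADM energy replaces ADM mass in the definition of $m_B$.
\end{remark}

The extensions constructed here contain matter, and the regions are not convex. Section~\ref{sec:questions} records the questions that this leaves open.

\section{Geometric Preliminaries}

\subsection{Initial data and the Bartnik mass}

All manifolds are smooth, connected, orientable and three-dimensional unless stated otherwise. The energy and momentum densities of an initial data set $(M,g,k)$ are given by
\[
16\pi\mu=R_g+(\tr k)^2-|k|^2,\qquad 8\pi J=\operatorname{div}k-d\tr k,
\]
and the \emph{dominant energy condition} (DEC) is $\mu\geq|J|$. We call $(M,g,k)$ \emph{asymptotically flat} if it is complete, without boundary, and has one end, on which $g-\delta=O_2(|x|^{-q})$ and $k=O_1(|x|^{-q-1})$ for some $q>1/2$, with $\mu$ and $J$ integrable. Under the DEC, the ADM mass $\sqrt{E^2-|P|^2}$ is well defined by the positive mass theorem \cite{SY,Witten}.

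\begin{definition}\label{def:mass}
Let $(\Omega,\gamma)$ be a compact Riemannian manifold with boundary. An \emph{extension} is an asymptotically flat initial data set $(M,g,k)$ that satisfies the DEC and contains $\Omega$, with $(g,k)=(\gamma,0)$ on $\Omega$. It is \emph{time-symmetric} if $k=0$ on $M$. The three admissibility conditions are:
\begin{itemize}
\item[(H)] $M$ contains no closed embedded two-sided surface $S$ with $H_S+\tr_Sk=0$ or $H_S-\tr_Sk=0$;
\item[(M)] $M$ contains no closed embedded two-sided minimal surface;
\item[(O)] $\Omega$ is \emph{outer-minimizing}: no bounded set containing it has smaller perimeter.
\end{itemize}
Having fixed one of them, let $m_B(\Omega,\gamma)$ be the infimum of the ADM mass over all extensions satisfying it. Let $m_R(\Omega,\gamma)$ be the infimum over the time-symmetric ones.
\end{definition}

Condition (H) goes back to Bartnik \cite{Bartnik89}, and (O) to Bray \cite{Bray}. A version of (M) for general initial data is used in \cite{AKMS}. When $k=0$, conditions (H) and (M) coincide.

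Our lower bound for $m_R$ rests on the following theorem. The exterior region in it is that of \cite[Lemma~4.1]{HI}.

\begin{theorem}[Bray--Kazaras--Khuri--Stern \cite{BKKS}]\label{thm:BKKS}
Let $(M,g)$ be asymptotically flat with $R_g\geq0$ and mass $m$. The end has an open neighborhood whose metric completion $M_{\rm ext}$ has compact, possibly empty, minimal boundary and the following property. There are harmonic functions $u^1,u^2,u^3$ on $M_{\rm ext}$, with vanishing normal derivative on $\partial M_{\rm ext}$ and $\nabla(u^i-x^i)\to0$ at infinity, such that
\[
\int_{M_{\rm ext}}\frac{|\nabla^2u^i|^2}{|\nabla u^i|}\leq16\pi m .
\]
\end{theorem}

\subsection{Outer-minimizing domains}

The next lemma is the argument of \cite[Positivity Property~9.1]{HI}, applied to a general mean convex foliation.

\begin{lemma}\label{lem:thin}
Let $T_b$, $0<b\leq b_0$, be an increasing family of compact domains in a Riemannian manifold. Suppose that their boundaries are connected, strictly mean convex and form a smooth foliation, and that $|\partial T_b|\to0$ as $b\to0$. Then there is $b_1\in(0,b_0/4]$ such that, for $b\leq b_1$, the domain $T_b$ is outer-minimizing in every asymptotically flat manifold that contains $T_{b_0}$ isometrically and satisfies {\rm(M)}. The number $b_1$ may be chosen uniformly under small $C^2$ perturbations of the metric.
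\end{lemma}

\begin{proof}
By the monotonicity formula, a properly embedded minimal surface in $\operatorname{int}T_{b_0}\setminus T_{b_0/4}$ that meets $\partial T_{b_0/2}$ has area at least some $a_0>0$. Choose $b_1$ so that $|\partial T_b|<a_0/2$ for $b\leq b_1$. These choices are stable under small perturbations.

Let $E$ minimize perimeter among bounded sets containing $T_b$. It exists because large coordinate spheres are barriers. Its boundary is a smooth minimal surface away from $T_b$, and has area less than $a_0$. Hence $\partial E$ misses $\partial T_{b_0/2}$. The part of $\partial E$ outside $T_{b_0/2}$ is then a closed minimal surface, so it is empty. Since the complement of $T_{b_0/2}$ is connected and unbounded, $E\subset T_{b_0/2}$. The unit normal field of the foliation has positive divergence, and integrating this divergence over $E\setminus T_b$ gives $|\partial E|\geq|\partial T_b|$.
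\end{proof}

\begin{lemma}\label{lem:trace}
If $T\subset M$ is a smooth compact outer-minimizing domain, then $\int_{\partial T}f\leq\int_M|\nabla f|$ for every compactly supported Lipschitz function $f\geq0$.
\end{lemma}

\begin{proof}
Let $E_t=\{f>t\}$. Comparing $T$ with $T\cup E_t$ shows that the perimeter of $E_t$ in $M\setminus T$ is at least $|\partial T\cap E_t|$. Now integrate over $t>0$ and use the coarea formula.
\end{proof}

\subsection{Conformal changes}

If $(\tilde g,\tilde k)=(w^4g,w^2k)$ with $w>0$, then
\[
16\pi\tilde\mu=w^{-4}\bigl(16\pi\mu-8w^{-1}\Delta w\bigr),\qquad
8\pi\tilde J=w^{-2}\bigl(8\pi J+4w^{-1}k(\nabla w,\cdot)\bigr).
\]
It follows that
\begin{equation}\label{eq:conformal}
2\pi w^4\bigl(\tilde\mu-|\tilde J|_{\tilde g}\bigr)\geq2\pi(\mu-|J|)+w^{-1}\bigl(-\Delta w-|k||\nabla w|\bigr).
\end{equation}
For a surface $S$ we also have
\begin{equation}\label{eq:conformalH}
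w^2\bigl(\tilde H_S-|\tr_S\tilde k|\bigr)\geq H_S-|\tr_Sk|-4w^{-1}|\nabla w| .
\end{equation}

We write $\smin$ for a mollification of the minimum function by a small even kernel. It is smooth, concave and nondecreasing in each argument, so it preserves superharmonicity. It does not depend on arguments that exceed the minimum by at least $1$, and it equals the smallest argument if all the others do so.

\section{Initial Data Foliated by Flat Planes}

Write points of $\R^3$ as $(\xi,z)$ with $\xi=(x,y)$, and put $r=(|\xi|^2+z^2)^{1/2}$. The symbols $\nabla'$ and $\Delta'$ denote the Euclidean gradient and Laplacian in $\xi$. Given smooth functions $N>0$ and $V$, define
\begin{equation}\label{eq:data}
\begin{gathered}
g=N^2dz^2+|d\xi-\nabla'V\,dz|^2,\qquad k=N\nabla_g^2z,\\
F=N^2+2\partial_zV+|\nabla'V|^2 .
\end{gathered}
\end{equation}
The horizontal planes are flat, with unit normal $\nu=N^{-1}(\partial_z+\nabla'V)$. These data are slices of pp-wave spacetimes. The case $V=0$ is \cite[Lemma~2.1]{HL}.

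\begin{proposition}\label{prop:data}
The data \eqref{eq:data} satisfy
\begin{equation}\label{eq:mu}
16\pi\mu=-N^{-2}\Delta'F,\qquad |J|=|\mu| .
\end{equation}
For horizontal indices $a,b$, the components of $k$ are
\begin{equation}\label{eq:k}
k_{ab}=\frac{\partial_a\partial_bV}{N},\qquad k(\partial_a,\nu)=-\frac{\partial_aN}{N},\qquad k(\nu,\nu)=-\frac{\nu(N)}{N}.
\end{equation}
If $\partial^2f$ denotes the coordinate Hessian of a function $f$, then
\begin{equation}\label{eq:hess}
\nabla_g^2f=\partial^2f+\tfrac12(\nabla'F\cdot\nabla'f)\,dz^2+\nu(f)\,k .
\end{equation}
\end{proposition}

\begin{proof}
The metric $g$ is induced on the graph $v=V(\xi,z)$ by
\[
\mathbf g=-2\,dz\,dv+F\,dz^2+|d\xi|^2 .
\]
For this metric $dz$ is parallel and null, with dual vector $-\partial_v$, and the Einstein tensor is $-\frac12(\Delta'F)\,dz^2$. The only nonzero Christoffel symbols with upper index other than $v$ are $\Gamma^a_{zz}=-\frac12\partial_aF$.

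Since $\nabla_gz=\nu/N$, the vector $n=\nu+N\partial_v$ is a unit timelike normal to the graph. Let $k'$ be the corresponding second fundamental form. For $f$ independent of $v$, the Gauss formula gives $\nabla_g^2f=\nabla^2_{\mathbf g}f+n(f)k'$, and $n(f)=\nu(f)$. Taking $f=z$ shows that $k'=k$, and \eqref{eq:hess} follows. Evaluating the Einstein tensor on $n$ gives \eqref{eq:mu}, because $dz(n)=|dz|_g=1/N$. Finally, \eqref{eq:k} follows by differentiating $\nabla_gz=\nu/N$, since the planes have second fundamental form $N^{-1}\partial_a\partial_bV$.
\end{proof}

\begin{corollary}\label{cor:spheres}
Suppose that $N\geq1/2$, $|\nabla'V|\leq1$ and $\xi\cdot\nabla'F\geq-2$. Then the coordinate sphere $S$ of radius $r$ satisfies
\[
H_S\geq\frac1{5r}-|\tr_Sk| .
\]
\end{corollary}

\begin{proof}
Let $\sigma=r^2/2$. By \eqref{eq:hess}, $\nabla^2\sigma\geq|d\xi|^2+\nu(\sigma)k$. Each tangent plane of $S$ contains a horizontal unit vector, so
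\[
H_S|\nabla\sigma|=\tr_S\nabla^2\sigma\geq1-|\nabla\sigma||\tr_Sk| .
\]
Moreover $|\nabla\sigma|\leq|\xi|+N^{-1}|z+\xi\cdot\nabla'V|\leq5r$.
\end{proof}

\begin{remark}\label{rem:barrier}
Suppose that all spheres $r=\mathrm{const}$ in an initial data set on $\R^3$ satisfy $H_S>|\tr_Sk|$. Any closed surface then satisfies $|H_S|>|\tr_Sk|$ at a point where $r$ is largest. Hence both (H) and (M) hold.
\end{remark}

\section{Flat Tubes and Their Displacement}\label{sec:tubes}

\subsection{The regions}

Let $e_1$ be the unit vector in the $x$-direction. Choose a smooth family of immersed arcs $c_\tau$ in $\R^3$, $0\leq\tau\leq\tau_0$, straight near their endpoints, with the following properties.
\begin{enumerate}
\item The arc descends through the slab $\{-1\leq z\leq2\}$ along the line $\xi=-e_1$, turns around below the slab, and ascends along the line $\xi=e_1$. It does not otherwise meet the slab.
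\item The arc $c_0$ has exactly one double point. It lies above the slab, where the descending strand meets the ascending one. Near this point the two strands of $c_\tau$ are perpendicular straight segments at distance $\tau$, lying in $\{x=0\}$ and $\{x=\tau\}$ respectively.
\end{enumerate}

On a neighborhood of the zero section of the normal bundle of $c_\tau$, define $D(t,n)=c_\tau(t)+n$ and $\gamma=D^*\delta$, where $t$ is arclength. Let $\varphi(t)\geq0$ be a smooth convex function, depending smoothly on $\tau$, that is positive at the endpoints and vanishes on a neighborhood of the curved part of the arc. For small $b$ put
\[
T_b=\{(t,n):|n|^2+\varphi(t)^2\leq b^2\}.
\]
Then $(T_b,\gamma)$ is a smooth flat ball, and $|\partial T_b|\leq Cb$. Its boundary is strictly mean convex. Indeed, over the curved part of the arc $H=b^{-1}+O(1)$. Over the straight ends the boundary is a convex surface of revolution with at least one positive principal curvature. Thus the family $T_b$ satisfies the hypotheses of Lemma~\ref{lem:thin}, with constants independent of $\tau$.

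For small $\tau>0$, the map $D$ embeds $T_b$ when $b<\tau/2$. It is not injective on the interior of $T_b$ when $b>\tau/2$.

\subsection{Separating the strands}

Fix a smooth function $\lambda(z)$ that equals $0$ for $z\leq1/4$ and $1$ for $z\geq3/4$. Fix a cutoff $\chi(\xi)$ that equals $1$ for $|\xi-e_1|\leq1/4$ and $0$ for $|\xi-e_1|\geq1/2$. For a small parameter $s>0$ let
\[
V_0=s\lambda'(z)\,x\,\chi(\xi),\qquad g_0=dz^2+|d\xi-\nabla'V_0\,dz|^2 .
\]
On $\{|\xi-e_1|\leq1/4\}$ we have $g_0=dz^2+|d(\xi-s\lambda e_1)|^2$. Hence $g_0$ is flat outside the solid torus
\[
\mathcal T=\{1/4\leq|\xi-e_1|\leq1/2,\ 1/4\leq z\leq3/4\}.
\]
Define $\iota=D+s\lambda(z)e_1$ over the ascending strand, from height $0$ onward, and $\iota=D$ over the rest of the arc. This is a local isometry from $\gamma$ to $g_0$, and it increases the distance between the crossing strands to $\tau+s$. Take $s$ and $\tau_0$ small, and then $b_0$ small compared with $s$. Then $\iota$ embeds $T_{b_0}$ in $\R^3$ for all $\tau\in[0,\tau_0]$, with image in any prescribed neighborhood of $c_0$. We identify $T_{b_0}$ with this image.

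\begin{proposition}\label{prop:riem}
For such parameters, $(T_{b_0},\gamma)$ has a time-symmetric extension $(\R^3,g_1)$ in which the sphere of coordinate radius $r$ has $H\geq1/r$, for all $r>0$.
\end{proposition}

\begin{proof}
Let $U$ be the Newtonian potential of arclength on $c_0$, plus that of a smooth compactly supported nonnegative density that is positive on $\{r\leq2\}$. Then $U$ is superharmonic and tends to $+\infty$ along $c_0$. Choose $C$ with $U-C\leq-1$ on $\mathcal T$, and put $h_0=\smin(0,U-C)$. This function is smooth, and vanishes on a neighborhood of $c_0$ that does not depend on $s$.

For small $s$ we have $\Delta_{g_0}U\leq-c<0$ on the compact set $\{r\leq2,\ U\leq C+1\}$. Also $g_0=\delta$ for $r\geq2$. Hence $\Delta_{g_0}h_0\leq0$ everywhere, and $\Delta_{g_0}h_0\leq-c$ on $\mathcal T$. The scalar curvature of $g_0$ is $O(s)$ and is supported in $\mathcal T$. Therefore $g_1=(1+C'sh_0)^4g_0$ has nonnegative scalar curvature for a large fixed $C'$ and all small $s$.

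This metric is asymptotically flat after a constant rescaling of coordinates, and it equals $g_0$ near $T_{b_0}$. Since $|g_1-\delta|+(1+r)|\partial g_1|=O(s)$, the bound on $H$ holds for small $s$.
\end{proof}

\section{Extensions of Small ADM Mass}\label{sec:small}

\subsection{The wave}

Let $F_0=2\partial_zV_0+|\nabla'V_0|^2$. This function is affine in $\xi$ for $|\xi-e_1|\leq1/4$. Thus $\Delta'F_0$ is $O(s)$ and is supported in $\mathcal T$. To correct its sign, put
\[
G=\smin\Bigl(0,\ -\tfrac15\log\bigl(|\xi-e_1||\xi+e_1|(1+|\xi|^2)\bigr)-C_1,\ C_2-\log|\xi|\Bigr),
\]
with $C_1$ and $C_2$ large. Then $G$ is smooth and superharmonic on $\R^2$, vanishes near $\pm e_1$, and has $\Delta'G<0$ on $\{1/4\leq|\xi-e_1|\leq1/2\}$. Fix $r_0\geq10$ so large that the arcs lie in $\{r<r_0/2\}$ and that $G=C_2-\log|\xi|$ for $|\xi|\geq r_0/2$.

Choose a smooth function $a(z)$ with values in $[0,1]$, supported in $(0,1)$ and equal to $1$ on $[1/4,3/4]$. Put $A(z)=\int_0^za$. For a large fixed $K$ and $\kappa=Ks$ we have
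\begin{equation}\label{eq:super}
\Delta'(F_0+\kappa aG)\leq0\quad\text{on }\R^3 .
\end{equation}
The logarithmic growth of $G$ is that of the Aichelburg--Sexl wave \cite{AS}. We will cut it off, after stretching the $z$-direction so that the cutoff costs little mass. In the spacetime, this stretching is a gradual boost of the slice.

\subsection{Stretching and cutting off}

Let $\beta$ be a smooth nonincreasing function that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Given radii $r_1\geq2r_0$ and $\rho\geq2r_1$, set
\[
\ell(r)=\int_0^r\bigl(1-\beta(t/r_0)\bigr)\beta(t/r_1)\,\frac{dt}{t},\qquad L^2=1+\kappa\,\ell(\infty).
\]
For fixed $s$ we have $L\to\infty$ as $r_1\to\infty$. Let $G_\rho$ agree with $G$ for $|\xi|\leq\rho$, and continue it as a radial function with $G_\rho'(t)=-\beta(t/\rho)/t$. Using its radial profile, put $\psi(r)=(1-\beta(r/r_0))G_\rho(r)$, which is zero for $r\leq r_0$. Define
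\begin{equation}\label{eq:choice}
\begin{gathered}
F=F_0+\kappa aG_\rho,\qquad
V=V_0-\tfrac12z\bigl(1+\kappa\ell(r)\bigr)+\tfrac12\kappa A(z)\psi(r),\\
N^2=F-2\partial_zV-|\nabla'V|^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:estimates}
For small $s$, formula \eqref{eq:choice} defines a smooth function $N\geq1/2$. The resulting data \eqref{eq:data} have the following properties, with $C$ independent of $s$, $r_1$ and $\rho$.
\begin{enumerate}
\item $|\nabla'V|+|\xi\cdot\nabla'F|+(1+r)|k|\leq Cs$ on $\R^3$.
\item $|N^2-L^2|+|\nabla'V|+r|k|\leq C/r$ for $r\geq2r_1$.
\item $(g,k)=(L^2dz^2+|d\xi|^2,0)$ for $r\geq3\rho$.
\item $(g,k)=(g_0,0)$ near $T_{b_0}$, provided $b_0$ is small.
\end{enumerate}
\end{lemma}

The proof is a direct calculation, given in Appendix~\ref{app}. We now fix $s$ so small that all of the above applies and that, by Corollary~\ref{cor:spheres}, the coordinate spheres satisfy
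\begin{equation}\label{eq:margin}
H_S-|\tr_Sk|\geq\frac1{10r}.
\end{equation}
We then fix $\tau_0$ and $b_0$. Only $r_1$ and $\rho$ will vary.

By \eqref{eq:mu} and \eqref{eq:super}, the DEC holds outside the ring
\[
\mathcal R=\{\rho\leq|\xi|\leq2\rho,\ 0\leq z\leq1\}.
\]
On $\mathcal R$ we have $\Delta'G_\rho=-\beta'(|\xi|/\rho)/(\rho|\xi|)$. Hence, for a fixed constant $K_0$,
\begin{equation}\label{eq:defect}
2\pi(|J|-\mu)\leq\frac{K_0\,a}{N^2\rho^2}\,\mathbf 1_{\mathcal R}.
\end{equation}

\subsection{Restoring the dominant energy condition}

\begin{proposition}\label{prop:small}
For every $\varepsilon>0$, the ball $(T_{b_0},\gamma)$ has an extension on $\R^3$ that is a time-symmetric Schwarzschild end of mass less than $\varepsilon$ outside a compact set. Its coordinate spheres satisfy $H_S-|\tr_Sk|\geq1/(20r)$.
\end{proposition}

\begin{proof}
We take $L$ large, and then $\rho$ large depending on $L$. Constants $C$ are independent of both, and constants $C_L$ are independent of $\rho$. Use the coordinates $X=(\xi,Lz)/\rho$, and let
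\[
\mathcal Lf=\rho^2\bigl(\Delta_gf-|k||\nabla f|\bigr).
\]
This operator is superadditive and positively homogeneous. Where $|X|\geq1/4$ we have $r\geq\rho/(4L)\geq2r_1$. Taking the trace of \eqref{eq:hess} and using Lemma~\ref{lem:estimates}, we find there that
\[
\mathcal Lf\geq\alpha^{ij}\partial_{X^i}\partial_{X^j}f-\omega|\partial_Xf| .
\]
Here $\alpha^{ij}=\rho^2g(dX^i,dX^j)$, and
\[
\alpha^{33}=\frac{L^2}{N^2},\qquad |\alpha^{ij}-\delta^{ij}|\leq\frac{C_L}{\rho},\qquad
0\leq\omega\leq\frac{C_L}{\rho}+\frac{C}{L^2}\mathbf 1_{\{|X|\leq3\}} .
\]
The last term comes from $\nabla'F/(2N^2)$. For $|X|\geq3L$ we have $\alpha^{ij}=\delta^{ij}$ and $\omega=0$.

Let $\phi(t)$ be smooth and nondecreasing, equal to $0$ for $t\leq1/4$, to $e^{-1/(t-1/4)}$ on $(1/4,3L]$, and to $1$ for $t\geq4L$. Put
\[
h(X)=\int_0^{|X|}\phi(t)\,t^{-2}\,dt .
\]
Its Euclidean Laplacian is $\Delta_Xh=\phi'(|X|)/|X|^2$. On $(1/4,3L]$ we have $\phi=(t-1/4)^2\phi'$. Thus $|\partial_Xh|+|\partial_X^2h|$ is at most $C\Delta_Xh$ for $|X|\leq3$, and at most $C_L\Delta_Xh$ for $|X|\leq3L$. For $L$ and then $\rho$ large, it follows that
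\begin{equation}\label{eq:Lh}
\mathcal Lh\geq\tfrac12\Delta_Xh\geq0\quad\text{on }\R^3 .
\end{equation}

Next let $B=(L/\rho)\int_0^zA$. As a function of $X^3$ it satisfies
\[
0\leq B\leq|X^3|,\qquad B'=A\in[0,1],\qquad B''=\rho a/L .
\]
Fix a cutoff $\zeta(X)\geq0$ that is supported in $\{1/2<|X|<4\}$ and equals $1$ on $\{1\leq|X|\leq3\}$. The latter set contains $\mathcal R$. Apart from $\zeta B''$, all terms in the first two derivatives of $\zeta B$ are bounded. Therefore
\begin{equation}\label{eq:LB}
\mathcal L(\zeta B)\geq\frac{L\rho\,\zeta a}{N^2}-C\,\mathbf 1_{\operatorname{supp}\zeta}.
\end{equation}
On $\operatorname{supp}\zeta$ the function $\Delta_Xh$ has a fixed positive lower bound. By \eqref{eq:Lh} and \eqref{eq:LB}, there is thus a constant $K_1$, independent of $L$ and $\rho$, such that
\[
w=1-\frac{K_1h+K_0\zeta B}{L\rho}
\qquad\text{satisfies}\qquad
-\Delta w-|k||\nabla w|\geq\frac{K_0\,\zeta a}{N^2\rho^2}.
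\]
For large $\rho$ we have $1/2\leq w\leq1$, and $w=1$ on $\{r\leq r_0\}$. By \eqref{eq:conformal} and \eqref{eq:defect}, the data $(w^4g,w^2k)$ satisfy the DEC. They agree with $(\gamma,0)$ on $T_{b_0}$.

Since $r\leq\rho|X|$, we have $r|\nabla w|\leq C/(L\rho)$. The bound for the spheres follows from \eqref{eq:conformalH} and \eqref{eq:margin}. Finally, for $|X|\geq4L$ we have $k=0$, the metric $g$ is Euclidean in the coordinates $\rho X$, and
\[
w=w_\infty+\frac{K_1}{L\,|\rho X|},\qquad \tfrac12\leq w_\infty\leq1 .
\]
This is a Schwarzschild end of mass $2w_\infty K_1/L$, which is less than $\varepsilon$ for large $L$.
\end{proof}

\section{The Obstruction in the Time-Symmetric Case}

We now show that time-symmetric extensions cannot behave in this way. Theorem~\ref{thm:BKKS} was applied to manifolds of small mass by Kazaras--Khuri--Lee \cite{KKL} and by Dong--Song \cite{DS}. As in \cite{DS}, we work on the set where the three harmonic functions have nearly orthonormal gradients. For a fixed metric and condition (M), part (1) below is essentially \cite[Theorem~5.1]{DS}.

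\begin{proposition}\label{prop:obstruction}
Let $(\Omega,\gamma)$ be compact with smooth boundary, and let $D\colon\Omega\to\R^3$ be an isometric immersion. Suppose that $\gamma_j\to\gamma$ in $C^2$, and that $(\Omega,\gamma_j)$ has a time-symmetric extension $(M_j,g_j)$ of mass $m_j\to0$.
\begin{enumerate}
\item If each extension satisfies {\rm(M)} or {\rm(O)}, then $D$ is injective on $\operatorname{int}\Omega$.
\item If each extension satisfies {\rm(O)}, then $|\partial\Omega|_\gamma\leq|\partial E|$ for every bounded Lipschitz domain $E\subset\R^3$ whose closure contains $D(\Omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $j$ and pass to subsequences freely. Let $u=(u^1,u^2,u^3)$ be given by Theorem~\ref{thm:BKKS}. The map $u\colon M_{\rm ext}\to\R^3$ is proper, and is a diffeomorphism between neighborhoods of infinity. Using the operator norm, put
\[
e=\min\bigl\{\tfrac12,\ \bigl|(\langle\nabla u^i,\nabla u^l\rangle)_{il}-I\bigr|\bigr\}.
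\]
The Gram matrix is singular on $\partial M_{\rm ext}$, so $e=1/2$ near this boundary. Extend $e$ by $1/2$ to the rest of $M$. Then $e$ is locally Lipschitz and tends to $0$ at infinity. On $\{e<1/2\}$ both $du$ and its inverse are uniformly bounded, and
\begin{equation}\label{eq:energy}
\int_{\{e<1/2\}}\bigl(|\nabla^2u|^2+|\nabla e|^2\bigr)\leq Cm .
\end{equation}

\medskip\noindent\emph{Step 1: counting preimages.}
Let $\eta_0\geq0$ be a Lipschitz function on $[0,\infty)$ that is constant near $0$ and vanishes on $[1/3,\infty)$. Put $\eta=\eta_0(e)$ and
\[
Q_\eta(p)=\Bigl(\sum_{u(q)=p}\eta(q)^2\Bigr)^{1/2},\qquad p\in\R^3 .
\]
Since $u$ is proper and is a local diffeomorphism near $\operatorname{supp}\eta$, this is locally a finite sum over smooth inverse branches of $u$. So $Q_\eta$ is locally Lipschitz, and it equals $\eta_0(0)$ near infinity. By the Cauchy--Schwarz inequality,
\[
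|\nabla Q_\eta(p)|^2\leq C\sum_{u(q)=p}|\nabla\eta(q)|^2 .
\]
The Sobolev inequality on $\R^3$, the area formula and \eqref{eq:energy} now give
\begin{equation}\label{eq:Q}
\|Q_\eta-\eta_0(0)\|_{L^6(\R^3)}^2\leq C\int_M|\nabla\eta|^2\leq C(\eta_0)\,m .
\end{equation}

Fix $\epsilon\in(0,1/10)$ and let $Z=\{\epsilon\leq e\leq2\epsilon\}$. First take $\eta_0$ equal to $0$ near $0$ and to $1$ on $[\epsilon,2\epsilon]$. The number of preimages of $p$ in $Z$ is an integer bounded by $Q_\eta(p)^2$, and hence by $Q_\eta(p)^6$. Therefore $|Z|\leq C_\epsilon m^3$.

From now on take $\eta_0$ equal to $1$ on $[0,\epsilon]$, equal to $0$ on $[2\epsilon,\infty)$, and linear in between. Then $\nabla\eta$ is supported in $Z$, so
\begin{equation}\label{eq:L1}
\int_M|\nabla\eta|\leq|Z|^{1/2}\|\nabla\eta\|_{L^2}\leq C_\epsilon m^2 .
\end{equation}

\medskip\noindent\emph{Step 2: $\eta\to1$ on $\Omega$.}
There is a fixed smooth domain $T\subset\Omega$ that is outer-minimizing in every $M_j$. Under (O) take $T=\Omega$. Under (M) take a small ball in the interior and apply Lemma~\ref{lem:thin}. The function $1-\eta$ has compact support, so Lemma~\ref{lem:trace} and \eqref{eq:L1} give $\int_{\partial T}(1-\eta)\to0$. Together with \eqref{eq:L1} and the Poincar\'e and trace inequalities, this shows that $\eta\to1$ in $W^{1,1}(\Omega)$. Since $\epsilon$ was arbitrary, $e\to0$ in measure on $\Omega$.

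\medskip\noindent\emph{Step 3: $u$ converges to $D$.}
Express $\eta\,du$ as a matrix in the $\gamma$-parallel coframe $dD$, extending it by zero where $\eta=0$. This matrix is bounded. Its gradient tends to $0$ in $L^2(\Omega)$, by \eqref{eq:energy} and the convergence $\gamma_j\to\gamma$. It therefore converges in $L^2$ to a constant matrix, which is orthogonal by Step 2. After composing $u$ with an orthogonal map, we have $\eta\,d(u-D)\to0$ in $L^2(\Omega)$.

Translate $u$ so that each component $v$ of $u-D$ has median $0$ on $\Omega\cap\{\eta=1\}$. The bounded function $\eta\arctan v$ has gradient tending to $0$ in $L^2(\Omega)$, so it converges to a constant. The choice of median forces this constant to be $0$. Hence $u\to D$ in measure on $\Omega$. These rigid motions do not affect \eqref{eq:Q}.

\medskip\noindent\emph{Step 4: conclusion.}
If $D$ is not injective on the interior, then two disjoint open balls $B_1,B_2\subset\Omega$ have the same image ball $B$. The area formula and Steps 2 and 3 give
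\[
\int_BQ_\eta^2\geq\int_{(B_1\cup B_2)\cap u^{-1}(B)}\eta^2|\det du|\longrightarrow2|B| .
\]
The left side tends to $|B|$ by \eqref{eq:Q}. This contradiction proves (1).

For (2), let $\theta\in C_c^\infty(\R^3)$ take values in $[0,1]$ and equal $1$ near $D(\Omega)$. The function $f=1-\eta^2(1-\theta\circ u)$ is nonnegative, Lipschitz and compactly supported on $M$. By Steps 2 and 3, $f\to1$ in $W^{1,1}(\Omega)$, so $\int_{\partial\Omega}f\to|\partial\Omega|_\gamma$. On the other hand, Lemma~\ref{lem:trace} and the area formula give
\[
\int_{\partial\Omega}f\leq\int_M|\nabla f|\leq2\int_M|\nabla\eta|+(1+C\epsilon)\int_{\R^3}|\nabla\theta|\,Q_\eta^2 .
\]
Let $j\to\infty$, using \eqref{eq:Q} and \eqref{eq:L1}, and then let $\epsilon\to0$. We obtain $|\partial\Omega|_\gamma\leq\int|\nabla\theta|$. Letting $\theta$ approximate the indicator function of $E$ from outside proves (2).
\end{proof}

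\section{Proof of the Main Theorem}

\begin{theorem}\label{thm:main}
Let $\Omega$ be the closed $3$-ball.
\begin{enumerate}
\item There is a flat metric $\gamma$ on $\Omega$, with strictly mean convex boundary, such that
\[
0=m_B(\Omega,\gamma)<m_R(\Omega,\gamma)<\infty
\]
under each of {\rm(H)}, {\rm(M)} and {\rm(O)}.
\item For every $\varepsilon>0$ there is a nonempty $C^2$-open set of smooth metrics $\gamma'$ on $\Omega$, with positive scalar curvature and strictly mean convex boundary, such that
\[
m_B(\Omega,\gamma')<\varepsilon\,m_R(\Omega,\gamma')<\infty
\]
under each of {\rm(H)}, {\rm(M)} and {\rm(O)}.
\item There is a smooth, strictly mean convex, embedded ball in $\R^3$ for which $0=m_B<m_R<\infty$ under {\rm(O)}.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $b_1$ be given by Lemma~\ref{lem:thin} for the tubes of Section~\ref{sec:tubes}. It can be chosen independently of $\tau$, because the two area bounds in the proof of that lemma are uniform in $\tau$. Fix a small $\tau$ with $0<\tau\leq\min(\tau_0,b_1)$.

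The extensions in Propositions~\ref{prop:riem} and~\ref{prop:small} satisfy (H) and (M), by Remark~\ref{rem:barrier}. By Lemma~\ref{lem:thin} they also satisfy (O) for every $T_b$ with $b\leq\tau$. Hence, under each of the three conditions,
\begin{equation}\label{eq:upper}
m_B(T_b,\gamma)=0,\qquad m_R(T_b,\gamma)<\infty\qquad\text{for }0<b\leq\tau .
\end{equation}

\medskip\noindent\emph{Proof of (1).}
Take $\Omega=T_\tau$. The map $D$ is not injective on its interior, so $m_R>0$ by Proposition~\ref{prop:obstruction}(1). Now use \eqref{eq:upper}.

\medskip\noindent\emph{Proof of (2).}
Again let $\Omega=T_\tau$. By Proposition~\ref{prop:obstruction}(1), there is $c>0$ such that $m_R\geq c$ on a $C^2$-neighborhood of $\gamma$. Let $(g,k)$ be an extension from Proposition~\ref{prop:small} of mass less than $c\varepsilon$.

In the coordinates of that proof, the function $t=|X|^2$ has a single critical point, at which $\Delta t>0$. Fix a sublevel set of $t$ that reaches into the Schwarzschild end. For large $\Lambda$, the function $f=-e^{\Lambda t}$ satisfies
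\[
-\Delta f-|k||\nabla f|=\Lambda e^{\Lambda t}\bigl(\Delta t+\Lambda|\nabla t|^2-|k||\nabla t|\bigr)>0
\]
on this set. Continue $f$ over the end as a smooth radial superharmonic function that is eventually harmonic. It is then bounded. By \eqref{eq:conformal}, the conformal factor $1+\delta f$ preserves the DEC for small $\delta>0$. It makes the scalar curvature positive on $T_{b_0}$, where $k=0$, and changes the mass by $O(\delta)$.

We next produce the same metric on $T_{b_0/2}$ in a time-symmetric extension. Let $P$ be the capacitary potential of $T_{b_0/2}$ in $(\R^3,g_1)$. Put $h_1=C-C'(1-P)$, where $C=\max_{T_{b_0}}f+2$ and $C'$ is so large that $h_1\leq f-2$ on $\partial T_{b_0}$. Define
\[
f_1=\begin{cases}
f&\text{on }T_{b_0/2},\\
\smin(f,h_1)&\text{on }T_{b_0}\setminus T_{b_0/2},\\
h_1&\text{outside }T_{b_0}.
\end{cases}
\]
Since $g=g_1$ on $T_{b_0}$, this function is smooth and $g_1$-superharmonic. Thus $(1+\delta f_1)^4g_1$ has nonnegative scalar curvature for small $\delta$.

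Both new extensions induce $\gamma_\delta=(1+\delta f)^4\gamma$ on $T_{b_0/2}$, and $R_{\gamma_\delta}>0$ there. If $\gamma'$ is sufficiently $C^2$-close to $\gamma_\delta$ on $\Omega$, extend $\gamma'-\gamma_\delta$ to a smooth $C^2$-small tensor supported in $\operatorname{int}T_{b_0/2}$. Adding it to either extension preserves the DEC and the mass.

For $\delta$ and $\gamma'-\gamma_\delta$ small, the coordinate spheres still satisfy $H_S>|\tr_Sk|$. This follows from \eqref{eq:conformalH}, since $r|\nabla f|$ and $r|\nabla f_1|$ are bounded. Hence both extensions satisfy (H) and (M), and Lemma~\ref{lem:thin} gives (O). We conclude that
\[
m_B(\Omega,\gamma')<c\varepsilon,\qquad c\leq m_R(\Omega,\gamma')<\infty .
\]

\medskip\noindent\emph{Proof of (3).}
When $b=\tau/2$, the two cylindrical pieces of $D(T_b)$ near the crossing touch at one point. Join them by a short solid cylinder of radius $t$ about their common normal. This removes at least $2\pi t^2$ of boundary area and adds $O(t^3)$. For a small fixed $t$ the area therefore strictly decreases, and the same remains true for $b$ slightly less than $\tau/2$. For such $b$ the map $D$ embeds $T_b$, while the conclusion of Proposition~\ref{prop:obstruction}(2) fails. Hence $m_R(T_b,\gamma)>0$ under (O), and \eqref{eq:upper} completes the proof.
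\end{proof}

\section{Consequences and Further Questions}\label{sec:questions}

\subsection{Minimizers}

For the metrics in Theorem~\ref{thm:main}(2) with $\varepsilon<1$, no time-symmetric extension attains $m_B$, and no sequence of such extensions approaches it. In particular, a static extension that attains $m_R$ for one of these regions would not solve the spacetime minimization problem.

\subsection{Reductions to the time-symmetric case}

The Jang equation reduces the positive energy theorem to its Riemannian case \cite{SY}, but it may alter the metric even where $k=0$. Theorem~\ref{thm:main} shows that such a change is unavoidable. No procedure can turn every admissible extension of $\Omega$ into an admissible time-symmetric one while fixing $\gamma$ and increasing the mass by at most a bounded factor.

\subsection{Convex regions and vacuum extensions}

The construction uses the fact that some horizontal sections of the tube are disconnected. It says nothing about Question~\ref{q} for regions with convex boundary. It also uses matter: the function $F$ vanishes near one arm and is a nonzero affine function near the other, so it cannot be harmonic on the horizontal planes. We do not decide whether the gap persists when only vacuum extensions are allowed.

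\appendix

\section{Estimates for the Stretched Wave}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:estimates}]
For $r\leq r_0$ we have $\ell=\psi=0$, and \eqref{eq:choice} reduces to
\[
V=V_0-\tfrac12z,\qquad N^2=1+\kappa aG .
\]
The bounds in (1) on this region follow from \eqref{eq:k}. Near $T_{b_0}$ we have $aG=0$, and $V_0$ is affine in $\xi$. So $g=g_0$ and $k=0$ there, which is (4).

For $r\geq r_0$ we have $V_0=F_0=0$, and
\begin{align*}
\nabla'V&=\frac\kappa2\,(A\psi'-z\ell')\,\frac{\xi}{r},\\
N^2&=1+\kappa\ell+\kappa\frac{z^2\ell'}{r}
+\kappa a\bigl(G_\rho(|\xi|)-\psi(r)\bigr)-\kappa\frac{zA\psi'}{r}-|\nabla'V|^2 .
\end{align*}
For $i=1,2$, the $i$-th derivatives of $\ell$, $\psi$ and the radial profile of $G_\rho$ are $O(r^{-i})$, uniformly in $r_1$ and $\rho$. Hence $\nabla'V=O(s)$, and its first derivatives are $O(s/r)$. Also $\xi\cdot\nabla'F=O(s)$.

On the support of $a$ we have $0\leq z\leq1$ and $r-|\xi|=z^2/(r+|\xi|)$. Since $\psi=G_\rho$ for $r\geq2r_0$, the function $a(G_\rho(|\xi|)-\psi(r))$ and its first derivatives are $O(r^{-2})$. The function $zA\psi'/r$ is $O(r^{-1})$. Its first derivatives are $O(r^{-2})$, because $zA'=za$ is bounded. Consequently
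\[
N^2=1+\kappa\ell+O(s),\qquad |\partial(N^2)|=O(s/r).
\]
As $\ell\geq0$, this gives $N\geq1/2$ for small $s$, and then \eqref{eq:k} gives (1).

For $r\geq2r_1$ we have $\ell'=0$ and $1+\kappa\ell=L^2$. Then $\nabla'V$ and $\partial_z\nabla'V$ are $O(r^{-1})$, and $\partial_a\partial_bV=O(r^{-2})$. It follows that $N^2=L^2+O(r^{-1})$ and $\partial(N^2)=O(r^{-2})$. Together with \eqref{eq:k}, this gives (2).

For $r\geq3\rho$ the function $\psi$ is constant, and it equals $G_\rho(|\xi|)$ on the support of $a$. Thus $N=L$ and $\nabla'V=0$, which gives (3).
\end{proof}

\end{document}
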